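\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\sA}{\mathbb{A}}
\newcommand{\sB}{\mathbb{B}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\CSP}{\textsc{CSP}}
\newcommand{\VCSP}{\textsc{VCSP}}
\DeclareMathOperator{\subw}{subw}
\DeclareMathOperator{\adw}{adw}
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cg}{cong}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\cost}{cost}
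\DeclareMathOperator{\Set}{Set}
\DeclareMathOperator{\expo}{expo}

\title{The parameterised complexity of unbounded-arity CSPs\\ seen from the other side}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The structure of a constraint satisfaction problem (CSP) of unbounded arity is described by a hypergraph. Marx [JACM'13] proved that CSPs over a recursively enumerable class of hypergraphs are fixed-parameter tractable exactly when the class has bounded submodular width, assuming the Exponential Time Hypothesis (ETH). It has remained open whether the weaker assumption FPT $\neq$ W[1] suffices, as it does for bounded arity. A refutation of ETH has recently been announced.

We prove that every recursively enumerable class of unbounded submodular width is W[1]-hard. In place of grid minors we use probability distributions over embeddings: for an absolute constant $c>0$, every graph with at most $cw/\log w$ edges has such a fractional embedding, of constant load, into every hypergraph of submodular width $w$. We extend the classification to general-valued CSPs with restricted left-hand sides of arbitrary arity. We also raise Marx's lower bounds on embedding power and adaptive width from $\Omega(w^{1/4})$ to $\Omega(w/\log w)$.
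\end{abstract}

\section{Introduction}

\subsection{Constraint Satisfaction Problems}

An instance of the constraint satisfaction problem (CSP) asks for an assignment of values to variables that satisfies a list of constraints. Equivalently, it asks for a homomorphism between two relational structures, or for the answer to a Boolean conjunctive query on a database. The scopes of the constraints form a hypergraph. For a class $\HH$ of hypergraphs, $p$-\CSP($\HH$) is the problem restricted to instances whose hypergraph is in $\HH$, parameterised by the number of variables.

When the arities are bounded, this problem is well understood. Grohe, Schwentick, and Segoufin~\cite{GSS01} showed that it is tractable for classes of bounded treewidth and W[1]-hard for all other recursively enumerable classes. Grohe~\cite{Grohe07} extended this to classes of left-hand side structures, where the treewidth of the cores is what matters. Carbonnel, Romero, and \v{Z}ivn\'y~\cite{CRZ22} extended it further to general-valued CSPs (VCSPs). All three hardness proofs encode the clique problem in a grid supplied by the Excluded Grid Theorem~\cite{RS86}.

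\subsection{CSPs of Unbounded Arity}

Once the arities are unbounded and relations are given as lists of tuples, classes of unbounded treewidth can be tractable. Bounded hypertree width~\cite{GLS02} and bounded fractional hypertree width~\cite{GM14} are both sufficient. Marx~\cite{Marx13} introduced the more general \emph{submodular width} and proved that $p$-\CSP($\HH$) is fixed-parameter tractable whenever it is bounded on $\HH$. He also proved the converse for recursively enumerable classes, assuming the Exponential Time Hypothesis (ETH). Chen, Gottlob, Lanzinger, and Pichler~\cite{CGLP20} carried this over to classes of structures, again under ETH.

The assumption is tied to the method. Marx embeds a graph with $m$ edges into a hypergraph $H$ of submodular width $w$ with depth $O(m/w^{1/4})$, provided that $m$ is large compared with $H$. This saves a growing factor in the exponent for 3-SAT. It does not give a parameterised reduction from the clique problem, which needs a bound on the depth that is independent of the size of the clique.

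To our knowledge, it has remained open whether unbounded submodular width implies W[1]-hardness. A recent preprint~\cite{OpenAI26} announces that ETH is false (see also~\cite{SH26}); if it is correct, then the hardness half of Marx's classification is vacuous. We answer the question in the affirmative. Our proofs do not depend on whether ETH holds.

\subsection{Contributions}

We prove three main results and draw some further consequences.

\paragraph{(1) Complexity classification}
Theorem~\ref{thm:main} states that $p$-\CSP($\HH$) is W[1]-hard for every recursively enumerable class $\HH$ of unbounded submodular width. Marx's classification therefore holds under FPT $\neq$ W[1]. Hardness persists when the relations are written out as truth tables, and counting solutions is \#W[1]-hard.

\paragraph{(2) Power of fractional embeddings}
Cliques need not embed with bounded depth into hypergraphs of large submodular width (Example~\ref{ex:blocks}), so the grid argument has no direct analogue. We use instead distributions over embeddings, which resemble the \emph{inverse fractional homomorphisms} of~\cite{CRZ22}. There, a single map is replaced by a distribution over maps, only the expected image is required to be bounded pointwise, and linear programming duality provides a weighting whenever no such distribution exists. A distribution is enough for a reduction because different bits of a value can follow different embeddings. Theorem~\ref{thm:embed} shows that a graph with $m$ edges has a fractional embedding of load $O(1+m\log w/w)$ into any hypergraph of submodular width $w$, with no lower bound on $m$. The one deep result that its proof imports is Marx's theorem on highly connected sets (Theorem~\ref{thm:marx}).

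\paragraph{(3) General-valued CSPs}
Combining our reduction with the valued cores of~\cite{CRZ22}, we remove the bound on the arity from the parameterised classification of VCSPs. The tractable classes are those whose cores have bounded submodular width (Theorem~\ref{thm:valued}).

\paragraph{(4) Additional results}
In Section~\ref{sec:related} we show that a hypergraph of submodular width $w$ has embedding power and adaptive width $\Omega(w/\log w)$. The bounds in~\cite{Marx13} are $\Omega(w^{1/4})$. We also compare the exponents in the running times for different hypergraphs.

\subsection{Related work}

Beyond bounded arity, Lanzinger~\cite{Lan22} obtained a classification under FPT $\neq$ W[1] for hypergraphs of degree two, by proving an excluded grid theorem for them. More recently he identified classes on which fixed-parameter tractability and polynomial-time solvability coincide~\cite{Lan26}. We consider only fixed-parameter tractability.

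Marx~\cite{Marx10} used concurrent flows to derive lower bounds for binary CSPs, and extended the technique to hypergraphs in~\cite{Marx13}; see also the linkage capacity of Curticapean, D\"oring, Neuen, and Wang~\cite{CDNW25}. Splitting a value into pieces amounts to embedding a blown-up graph, as in~\cite{Marx10}. Fan, Koutris, and Zhao~\cite{FKZ23} studied embeddings of cliques into hypergraphs. Bringmann and Gorbachev~\cite{BG26} showed that for graphs the resulting clique embedding power is at least the square root of the treewidth, up to polylogarithmic factors, and that the square root is necessary.

Several of our tools are classical for graphs. The passage from dual weights to a sparse cut follows Leighton and Rao~\cite{LR99}. A logarithmic loss that depends on the width rather than on the number of vertices appears in the work of Feige, Hajiaghayi, and Lee~\cite{FHL08}. Balls with exponentially distributed radii were used by Bartal~\cite{Bartal96}, and routing through a random intermediate vertex is due to Valiant~\cite{Val82}. The main new step is Proposition~\ref{prop:fan}. It extracts from an extremal flow many \emph{fixed} hyperedges, each of which sends a full unit of flow to a common distribution, with constant total load.

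\section{Preliminaries}

Logarithms are to base two unless written $\ln$. All constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ are absolute, except in the running times of Section~\ref{sec:related}. For fpt-reductions and the classes W[1] and \#W[1] see~\cite{FG06}. The problem $p$-\textsc{Clique} is W[1]-complete, and its counting version is \#W[1]-complete.

\paragraph{Hypergraphs}
A \emph{hypergraph} $H=(V,E)$ has a finite non-empty vertex set $V$ and a set $E$ of non-empty subsets of $V$, called edges, whose union is $V$. A \emph{graph} is a hypergraph whose edges have size two; in particular it has no isolated vertices. Two distinct vertices are \emph{adjacent} if some edge contains both. Paths, connected sets, and components refer to this adjacency. A single vertex is a path, and connected sets are non-empty. Since the vertices of an edge are pairwise adjacent, a shortest path between two vertices within a connected set has at most two vertices in any edge.

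For a function $\mu$ on $V$ we write $\mu(X)=\sum_{v\in X}\mu(v)$. A \emph{fractional independent set} is a function $\mu:V\to[0,1]$ with $\mu(e)\le1$ for all $e\in E$. A \emph{weighting} is a function $s:E\to\mathbb{R}_{\ge0}$. For $S\subseteq V$ we put
\[
|s|=\sum_{e\in E}s(e),\qquad s[S]=\sum_{e\in E:\ e\cap S\neq\emptyset}s(e).
\]

\paragraph{CSPs}
An instance with hypergraph $H=(V,E)$ has a finite domain $D_v$ for each $v\in V$ and a relation $R_e\subseteq\prod_{v\in e}D_v$ for each $e\in E$. Domains and relations are listed explicitly. A \emph{solution} is an element of $\prod_{v\in V}D_v$ whose restriction to each $e$ lies in $R_e$. In the \emph{truth table} representation~\cite{Marx11}, the relation $R_e$ is given instead by one bit for each element of $\prod_{v\in e}D_v$.

\paragraph{Submodular width}
A \emph{tree decomposition} of $H$ is a tree whose nodes are labelled by subsets of $V$, called bags, such that each edge is contained in a bag and the bags containing any given vertex form a subtree. For $b:2^V\to\mathbb{R}_{\ge0}$, the \emph{$b$-width} of $H$ is the minimum, over tree decompositions, of the largest value of $b$ on a bag. The \emph{submodular width} $\subw(H)$ is the supremum of the $b$-widths over monotone submodular $b$ with $b(\emptyset)=0$ and $b(e)\le1$ for all $e\in E$. Restricting $b$ to fractional independent sets gives the \emph{adaptive width} $\adw(H)$. We have $1\le\adw(H)\le\subw(H)$.

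For disjoint $X,Y\subseteq V$, a \emph{fractional $(X,Y)$-separator} is a weighting $s$ such that $s[P]\ge1$ for every path $P$ from $X$ to $Y$. Given a fractional independent set $\mu$, a set $W\subseteq V$ is \emph{$(\mu,\lambda)$-connected} if, for all disjoint $X,Y\subseteq W$, every fractional $(X,Y)$-separator $s$ has $|s|\ge\lambda\min\{\mu(X),\mu(Y)\}$.

\begin{theorem}[{\cite[Theorem~5.1]{Marx13}}]\label{thm:marx}
There is a constant $\lambda>0$ such that, whenever $\subw(H)>\frac32(w+1)$, the hypergraph $H$ has a fractional independent set $\mu$ and a $(\mu,\lambda)$-connected set $W$ with $\mu(W)\ge w$.
\end{theorem}

\section{Fractional embeddings}

This section defines the objects used in our reductions and establishes their two basic properties.

\begin{definition}
Let $G$ be a graph and $H=(V,E)$ a hypergraph. A \emph{fractional embedding} of $G$ into $H$ consists of a map $\pi:E(G)\to E$ and, for each $x\in V(G)$, a probability distribution $\omega_x$ over connected subsets of $V$. Every set in the support of $\omega_x$ must meet $\pi(f)$ for every edge $f$ of $G$ containing $x$. The \emph{load} of the fractional embedding is
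\[
\max_{e\in E}\ \sum_{x\in V(G)}\Ex_{S\sim\omega_x}|S\cap e|.
\]
The embedding is \emph{integral} if each $\omega_x$ is supported on one set.
\end{definition}

Integral embeddings and their loads are the embeddings and edge depths of~\cite{Marx13}. For fixed $\pi$, minimising the load is a linear program with rational data. Hence a fractional embedding of minimum load, with rational probabilities, can be computed from $G$ and $H$ whenever one exists.

\begin{remark}
The image of an integral embedding is the function that counts, for each $v\in V$, the sets containing $v$. A fractional embedding has load at most $\ell$ exactly when its expected image is pointwise at most $\ell\mu$ for some fractional independent set $\mu$. This corresponds to the inequality $\omega(\sA)\le\sB$ that defines an inverse fractional homomorphism $\omega$ in~\cite{CRZ22}. Note that the map $\pi$ is not random: each constraint will have to be checked in one place.
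\end{remark}

\begin{example}\label{ex:blocks}
Let $q\ge2$, and let $H_q$ have $q^2$ vertices and all sets of size $2q$ as edges. Every integral embedding of the clique $K_q$ has load at least $q$, since some edge contains a vertex from each of the $q$ sets. On the other hand, split the vertices into blocks $U_1,\dots,U_q$ of size $q$. Let $\omega_i$ be uniform over the singletons in $U_i$, and put $\pi(\{i,j\})=U_i\cup U_j$. This fractional embedding has load $2$. The function $\mu\equiv1/(2q)$ shows that $\subw(H_q)\ge q/2$, as some bag of any tree decomposition contains all the vertices.
\end{example}

\subsection{Fans}

All our fractional embeddings come from the following structure, which does not depend on $G$.

\begin{definition}
A \emph{fan of size $k$} in $H$ consists of edges $e_1,\dots,e_k$, not necessarily distinct, a probability distribution $\nu$ on $V$, and random paths $P_1,\dots,P_k$. The path $P_a$ always starts in $e_a$, and its last vertex has distribution $\nu$. The \emph{load} of the fan is $\max_{e\in E}\sum_{a=1}^k\Ex|P_a\cap e|$.
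\end{definition}

\begin{proposition}\label{prop:fan-embed}
If $H$ has a fan of size $k$ and load $\ell$, then every graph $G$ with $m$ edges has a fractional embedding into $H$ of load at most $2\ell\lceil m/k\rceil$.
\end{proposition}

\begin{proof}
Give each edge $f$ of $G$ an index $a(f)\in\{1,\dots,k\}$, using each index at most $\lceil m/k\rceil$ times, and put $\pi(f)=e_{a(f)}$. To sample from $\omega_x$, draw $z\sim\nu$. For each $f\ni x$, draw a path from the distribution of $P_{a(f)}$ conditioned on ending in $z$. The union $S$ of these paths is connected and meets each $\pi(f)$ with $f\ni x$. Without the conditioning on $z$, the path drawn for $f$ is distributed as $P_{a(f)}$. Thus for every $e\in E$,
\[
\sum_x\Ex_{S\sim\omega_x}|S\cap e|\le\sum_x\sum_{f\ni x}\Ex|P_{a(f)}\cap e|\le2\lceil m/k\rceil\,\ell.\qedhere
\]
\end{proof}

\subsection{Reductions}

\begin{proposition}\label{prop:reduce}
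There are a computable function $g$ and an algorithm with the following property. Suppose that $G$ has a fractional embedding into $H$ of load at most $\ell$. Given $H$ and a CSP instance $I$ of size $N\ge2$ with graph $G$, the algorithm computes in time $g(G,H)N^{\ell+2}$ an instance $J$ with hypergraph $H$ such that
\begin{enumerate}
\item the solutions of $J$ are in bijection with those of $I$, and
\item $\prod_{v\in e}|D_v|\le g(G,H)N^{\ell}$ for every edge $e$ of $H$, where $D_v$ are the domains of $J$.
\end{enumerate}
\end{proposition}

\begin{proof}
Compute a fractional embedding $(\pi,(\omega_x)_x)$ of minimum load. We may assume that $\ell$ equals this load. Encode the values of $I$ by distinct strings of $L=\lceil\log N\rceil$ bits. A \emph{position} is a pair $(x,j)$ with $x\in V(G)$ and $1\le j\le L$. Assign to each position $(x,j)$ a set $S_{x,j}$ in the support of $\omega_x$, so that for each $x$ any set $S$ is used at most $\lceil\omega_x(S)L\rceil$ times. This is possible because these numbers sum to at least $L$.

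For $v\in V$, let $B_v=\{(x,j):v\in S_{x,j}\}$ and $D_v=\{0,1\}^{B_v}$. For $e\in E$, let $B_e=\bigcup_{v\in e}B_v$. If $\pi(\{x,y\})=e$, then $B_e$ contains all positions of $x$ and of $y$. The relation $R_e$ consists of the tuples $(t|_{B_v})_{v\in e}$, where $t$ ranges over the elements of $\{0,1\}^{B_e}$ with the following property: for every edge $\{x,y\}$ of $G$ with $\pi(\{x,y\})=e$, the strings $t(x,\cdot)$ and $t(y,\cdot)$ encode a pair allowed by $I$ on $\{x,y\}$.

A solution of $I$ assigns a bit to every position, and its restrictions to the sets $B_v$ form a solution of $J$. Conversely, take a solution of $J$. Adjacent vertices of $S_{x,j}$ agree on the position $(x,j)$, because they lie in a common edge. As $S_{x,j}$ is non-empty and connected, the position receives exactly one bit. Every vertex of $G$ lies in an edge, and every edge $f$ of $G$ is checked by $R_{\pi(f)}$. So the resulting strings encode a solution of $I$. The two constructions are mutually inverse, which proves (1).

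For (2), we have
\[
\sum_{v\in e}|B_v|=\sum_{x,j}|S_{x,j}\cap e|\le\sum_x\sum_{S\subseteq V}(\omega_x(S)L+1)\,|S\cap e|\le\ell L+|V(G)|\,2^{|V|}\,|V|,
\]
and $2^{\ell L}\le(2N)^\ell$, where $\ell\le|V(G)|\,|V|$. To compute $R_e$, go through $\prod_{v\in e}D_v$ and test each tuple by scanning $I$. This gives the stated running time.
\end{proof}

\section{Complexity of $p$-\CSP($\HH$)}

We can now state the classification.

\begin{theorem}[\textbf{Complexity classification}]\label{thm:main}
Let $\HH$ be a recursively enumerable class of hypergraphs. If $\HH$ has unbounded submodular width, then $p$-\CSP($\HH$) is W[1]-hard. Hence, unless FPT $=$ W[1], the following statements are equivalent:
\begin{enumerate}
\item $p$-\CSP($\HH$) is fixed-parameter tractable.
\item $\HH$ has bounded submodular width.
\end{enumerate}
\end{theorem}

The implication $(2)\Rightarrow(1)$ is Marx's algorithm~\cite[Theorem~4.1]{Marx13}.

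\paragraph{Corollaries of the complexity classification}
ETH implies FPT $\ne$ W[1], so Theorem~\ref{thm:main} contains the classification in~\cite{Marx13}. If all edges have size at most $r$, then $\mu\equiv1/r$ gives $\subw(H)\ge(\tw(H)+1)/r$, where $\tw$ denotes treewidth. So we recover the hardness result of~\cite{GSS01}. A truth table can be converted into a list in polynomial time, so Proposition~\ref{prop:hard} below also gives the same classification for truth tables.

\subsection{Hardness}

The proof uses one fact from Section~\ref{sec:power}: by Theorem~\ref{thm:embed}, the clique $K_q$ has a fractional embedding of load at most $128$ into every hypergraph whose submodular width is large enough in terms of $q$.

\begin{proposition}\label{prop:hard}
Let $\HH$ be a recursively enumerable class of unbounded submodular width. There is an fpt-reduction from $p$-\textsc{Clique} to $p$-\CSP($\HH$) that preserves the number of solutions, even when relations are given as truth tables. In particular, counting solutions is \#W[1]-hard.
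\end{proposition}

\begin{proof}
Suppose that we are asked for a clique of size $q\ge2$ in an input graph whose vertices are $1,\dots,n$. Let $I$ be the instance with graph $K_q$ and domains $\{1,\dots,n\}$ whose constraint on $i<j$ allows the pairs $(u,v)$ of adjacent vertices with $u<v$. Its solutions correspond to the cliques of size $q$.

Enumerate $\HH$ until a hypergraph $H$ appears into which $K_q$ has a fractional embedding of load at most $128$. This condition is decidable, and the search terminates by Theorem~\ref{thm:embed}. Hence both the time spent and the size of $H$ are bounded by a computable function of $q$. Now apply Proposition~\ref{prop:reduce}. In time $g(K_q,H)N^{130}$, where $N$ is the size of $I$, we obtain an instance with hypergraph $H$ and the same number of solutions. By item (2) of that proposition, its truth tables can be written in fpt time as well.
\end{proof}

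\section{Power of fractional embeddings}\label{sec:power}

This section proves the structural theorem behind the classification. Section~\ref{sub:flows} introduces a flow parameter $\gamma(H)$. Section~\ref{sub:fans} constructs a fan of size greater than $2/\gamma(H)$, and Section~\ref{sub:width} bounds the submodular width in terms of $\gamma(H)$.

\begin{theorem}[\textbf{Power of fractional embeddings}]\label{thm:embed}
There is a constant $c>0$ such that every hypergraph $H$ with $w=\subw(H)\ge2$ has a fan of load at most $64$ and size at least $cw/\log w$. Consequently, every graph with $m$ edges has a fractional embedding into $H$ of load at most
\[
128\left\lceil\frac{m\log w}{cw}\right\rceil.
\]
\end{theorem}

The size of the fan is optimal up to the value of $c$.

\begin{example}
Let $H$ be a cubic expander on $n$ vertices, so that $w\ge(\tw(H)+1)/2=\Omega(n)$. Consider a fan of size $k$ and load at most $64$. No edge occurs more than $64$ times among $e_1,\dots,e_k$. Hence, for large $k$ and any vertex $z$, at least half of the $e_a$ are at distance $\Omega(\log k)$ from $z$. All paths end in the same distribution, so $\sum_a\Ex|P_a|=\Omega(k\log k)$. This sum is at most $64n$, and therefore $k=O(w/\log w)$.
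\end{example}

\subsection{Flows}\label{sub:flows}

Fix $H=(V,E)$. A \emph{route} from $u$ to $v$ is a triple $(u,S,v)$, where $S$ is a connected set containing $u$ and $v$. The route \emph{meets} an edge $e$ if $S\cap e\ne\emptyset$.

\begin{definition}
Let $\nu$ be a probability distribution on $V$. A \emph{$\nu$-flow} is a non-negative function $F$ on routes such that
\[
F(u,v):=\sum_S F(u,S,v)\le\nu(u)\nu(v)\qquad\text{for all }u,v\in V.
\]
Its \emph{value} $\val(F)$ is the total weight of all routes. Its \emph{congestion} $\cg(F)$ is the maximum, over $e\in E$, of the total weight of the routes that meet $e$. The flow is \emph{complete} if $\val(F)=1$. We let $\gamma=\gamma(H)$ be the minimum congestion of a complete $\nu$-flow, over all choices of $\nu$.
\end{definition}

A complete $\nu$-flow is thus the distribution of a random route whose ends are independent samples from $\nu$. One exists when $\nu$ is supported on a single vertex, and the minimum is attained by compactness. Every route meets an edge, so $1/|E|\le\gamma\le1$.

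Because $\gamma$ is minimised over $\nu$, discarding a small part of the demand cannot reduce the congestion by much. Both halves of the proof rest on this observation.

\begin{lemma}\label{lem:repair}
For every $\nu$, every $\nu$-flow $F$ with $\val(F)\ge7/8$ satisfies $\cg(F)\ge\gamma/8$.
\end{lemma}

\begin{proof}
All vertices $u,u',v$ below range over the support of $\nu$. Put $p(u,v)=F(u,v)/(\nu(u)\nu(v))\in[0,1]$ and
\[
U=\Big\{u:\sum_v\nu(v)p(u,v)\ge3/4\Big\}.
\]
The $\nu$-average of the non-negative function $u\mapsto1-\sum_v\nu(v)p(u,v)$ is at most $1/8$. Markov's inequality gives $\nu(U)\ge1/2$. For $u,u'\in U$,
\begin{equation}\label{eq:overlap}
\sum_v\nu(v)\min\{p(u,v),p(u',v)\}\ge\sum_v\nu(v)\big(p(u,v)+p(u',v)-1\big)\ge1/2.
\end{equation}

Let $\nu'$ be $\nu$ conditioned on $U$, and draw $u,u'$ independently from $\nu'$. Draw $v$ with probability proportional to $\nu(v)\min\{p(u,v),p(u',v)\}$. Finally, draw a route $(u,S,v)$ with probability $F(u,S,v)/F(u,v)$, and a route $(u',S',v)$ in the same way. The distribution of $(u,S\cup S',u')$ is a complete $\nu'$-flow.

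By~\eqref{eq:overlap}, a given pair $(u,v)$ is drawn with probability at most $2\nu(u)\cdot2\nu(v)p(u,v)=4F(u,v)$. So a given route is drawn first with probability at most four times its weight in $F$. The same holds for the second route. Hence $S\cup S'$ meets any given edge with probability at most $8\cg(F)$, and $\gamma\le8\cg(F)$.
\end{proof}

\subsection{From flows to fans}\label{sub:fans}

A complete flow may be spread very thinly over its end vertices, whereas a fan needs edges that each emit a whole unit. We find such edges at the places where an optimal flow is congested.

\begin{proposition}\label{prop:fan}
$H$ has a fan of load at most $64$ and size $k>2/\gamma$.
\end{proposition}

\begin{proof}
Let $F$ be a complete $\nu$-flow of congestion $\gamma$, and put $\theta=\gamma/16$. Starting from $F$, repeat the following for $a=1,2,\dots$ while the remaining flow has congestion greater than $\theta$. Choose an edge $e_a$ that is met by remaining routes of total weight greater than $\theta$. Subtract from the remaining flow a flow $F_a$ of value exactly $\theta$, all of whose routes meet $e_a$.

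The process stops after some number $k$ of steps, and $F_1+\dots+F_k\le F$ pointwise. What remains is a $\nu$-flow of value $1-k\theta$ and congestion at most $\theta<\gamma/8$. By Lemma~\ref{lem:repair}, $1-k\theta<7/8$. Thus $k>2/\gamma$.

We define $P_a$ in two stages. First draw a route $(u,S,v)$ from the distribution $F_a/\theta$. Then draw a route $(v,S',z)$, with the same $v$, with probability $F(v,S',z)/\nu(v)$. As $F$ is complete, $F(v,z)=\nu(v)\nu(z)$. So these probabilities sum to one, and $z$ has distribution $\nu$ whatever $v$ is. The set $S\cup S'$ is connected, meets $e_a$, and contains $z$. Let $P_a$ be a shortest path within $S\cup S'$ from a vertex of $e_a$ to $z$.

It remains to bound the load. Summed over $a$, the probability that a given route is drawn in the first stage is at most $1/\theta$ times its weight in $F$. In particular, if $q_a(v)$ is the probability that the first route for $a$ ends in $v$, then $\sum_aq_a(v)\le\nu(v)/\theta$. Summed over $a$, the probability that $(v,S',z)$ is drawn in the second stage is therefore
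\[
\sum_aq_a(v)\,\frac{F(v,S',z)}{\nu(v)}\le\frac{F(v,S',z)}{\theta}.
\]
It follows that $\sum_a\Pr[P_a\cap e\ne\emptyset]\le2\gamma/\theta=32$ for every edge $e$. Since $|P_a\cap e|\le2$, the load is at most $64$.
\end{proof}

\subsection{From submodular width to flows}\label{sub:width}

\begin{proposition}\label{prop:width}
$\subw(H)=O\big(\gamma^{-1}\log(2/\gamma)\big)$.
\end{proposition}

For a weighting $s$, let $d_s(u,v)$ be the minimum of $s[S]$ over connected sets $S$ containing $u$ and $v$, or $\infty$ if there is no such set. The function $d_s$ is symmetric. It satisfies the triangle inequality because $s[S\cup S']\le s[S]+s[S']$. Note that $d_s(v,v)=s[\{v\}]$ need not be zero. The first lemma obtains a weighting from the non-existence of a flow.

\begin{lemma}\label{lem:dual}
For every probability distribution $\nu$ on $V$ there is a weighting $s$ with $|s|\le16/\gamma$ such that, for independent $u,v\sim\nu$,
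\[
\Pr[d_s(u,v)>1/16]\ge1/15.
\]
\end{lemma}

\begin{proof}
Consider the linear program that maximises $\val(F)$ over $\nu$-flows with $\cg(F)\le\gamma/16$. By Lemma~\ref{lem:repair} its optimum is less than $7/8$. By duality there are a weighting $s$ and numbers $y(u,v)\ge0$ such that $s[S]+y(u,v)\ge1$ for every route $(u,S,v)$, and
\[
\frac{\gamma}{16}\,|s|+\sum_{u,v}\nu(u)\nu(v)\,y(u,v)<\frac78.
\]
This gives the bound on $|s|$. If $d_s(u,v)\le1/16$, then $y(u,v)\ge15/16$. So this event has probability less than $\frac78\cdot\frac{16}{15}=\frac{14}{15}$.
\end{proof}

The second lemma turns distant pairs into distant sets. The loss must depend on $|s|$ alone, and not on the number of vertices.

\begin{lemma}\label{lem:separate}
Let $\nu$ be a probability distribution with $\nu(v)\le1/60$ for all $v$. Let $t\ge1$, and let $s$ be a weighting with $|s|\le t$ and $\Pr_{u,v\sim\nu}[d_s(u,v)>1/16]\ge1/15$. Then the support of $\nu$ has disjoint subsets $X,Y$ with $\nu(X),\nu(Y)\ge1/240$ and
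\[
d_s(u,v)\ge\rho:=\frac{1}{15360\ln(15360\,t)}\qquad\text{for all }u\in X,\ v\in Y.
\]
\end{lemma}

\begin{proof}
Write $d=d_s$, $\delta=1/256$, and $\beta=64\ln(15360\,t)$. Then $\rho=1/(240\beta)<\delta$. Call a vertex $v$ \emph{heavy} if $s[\{v\}]\ge\delta$, and \emph{light} otherwise. A \emph{block} is a component of the set of light vertices. A block $K$ is \emph{small} if $s[K]<\delta$, and \emph{large} otherwise. Let $\Lambda$ be the union of the large blocks.

\begin{claim}\label{cl:net}
There are $r_1,\dots,r_n\in\Lambda$, with $n\le256t$, such that every $v\in\Lambda$ satisfies $d(r_i,v)\le4\delta$ for some $i$.
\end{claim}

\begin{proof}
For $v\in\Lambda$, grow a connected set from $\{v\}$ inside the block of $v$, one vertex at a time. Each step increases $s[\cdot]$ by less than $\delta$. So we reach a connected set $T_v\ni v$ with $\delta\le s[T_v]<2\delta$. Let $\{r_1,\dots,r_n\}\subseteq\Lambda$ be maximal such that no edge meets two of $T_{r_1},\dots,T_{r_n}$. Then $n\delta\le|s|\le t$. By maximality, for every $v\in\Lambda$ some edge meets both $T_v$ and one of the $T_{r_i}$. Then $T_v\cup T_{r_i}$ is connected, and $d(r_i,v)<4\delta$.
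\renewcommand{\qedsymbol}{$\blacksquare$}\end{proof}

We define a random partition of $V$. Each heavy vertex forms a part, and so does each small block. Let $Z_1,\dots,Z_n$ be independent exponential random variables of rate $\beta$. A vertex $v\in\Lambda$ is put into part $i$ for the least $i$ with $d(r_i,v)\le4\delta+Z_i$. Such an $i$ exists by Claim~\ref{cl:net}. Call $v\in V$ \emph{safe} if every $u$ with $d(u,v)<\rho$ lies in the same part as $v$.

\begin{claim}\label{cl:safe}
Every vertex is safe with probability at least $1-1/120$.
\end{claim}

\begin{proof}
If $v$ is heavy, then $d(u,v)\ge\delta>\rho$ for all $u$, so $v$ is safe. Let $v$ be light, and put $U=\{v\}\cup\{u:d(u,v)<\rho\}$. A connected set $S$ with $s[S]<\rho$ contains only light vertices. So $U$ lies in the block of $v$, and $v$ is safe if that block is small.

Suppose that $v\in\Lambda$, and let $m_i=\min_{u\in U}d(r_i,u)$. By the triangle inequality, $d(r_i,u)\le m_i+2\rho$ for all $u\in U$. Let $i$ be the least index with $4\delta+Z_i\ge m_i$. No vertex of $U$ is put into an earlier part. Hence, if $4\delta+Z_i\ge m_i+2\rho$, then all of $U$ is put into part $i$. The $Z_j$ are independent and memoryless. So, conditionally on the value of $i$, this inequality fails with probability at most $1-e^{-2\beta\rho}\le2\beta\rho=1/120$.
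\renewcommand{\qedsymbol}{$\blacksquare$}\end{proof}

The probability that some $Z_i$ exceeds $4\delta$ is at most $ne^{-\beta/64}\le1/60$. If none does, then any two distinct vertices in the same part are at distance at most $16\delta=1/16$. Now draw $u,v\sim\nu$, independently of each other and of the partition. We have $\Pr[u=v]\le1/60$. Using Claim~\ref{cl:safe}, the probability that $u$ and $v$ are both safe and lie in different parts is at least
\[
\frac1{15}-\frac1{60}-\frac1{60}-\frac2{120}=\frac1{60}.
\]
Colour the parts red or blue, uniformly and independently. Let $X$ and $Y$ be the sets of safe red and safe blue vertices in the support of $\nu$. Then
\[
\Ex[\nu(X)\nu(Y)]=\Pr[u\in X,\ v\in Y]\ge\frac14\cdot\frac1{60}.
\]
Fix an outcome with $\nu(X)\nu(Y)\ge1/240$. Both factors are at least $1/240$. A vertex of $X$ and a vertex of $Y$ are safe and lie in different parts, so their distance is at least $\rho$.
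\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:width}]
Since $\gamma\le1$, we may assume that $\subw(H)\ge120$. Theorem~\ref{thm:marx} gives a fractional independent set $\mu$ and a $(\mu,\lambda)$-connected set $W$ with $\mu(W)\ge\subw(H)/2\ge60$. Let $\nu(v)=\mu(v)/\mu(W)$ for $v\in W$, and $\nu(v)=0$ otherwise. Then $\nu(v)\le1/60$ for all $v$.

Take $s$ from Lemma~\ref{lem:dual}, and take $X,Y\subseteq W$ and $\rho$ from Lemma~\ref{lem:separate} with $t=16/\gamma$. Every path $P$ from $X$ to $Y$ has $s[P]\ge\rho$, so $s/\rho$ is a fractional $(X,Y)$-separator. As $W$ is $(\mu,\lambda)$-connected,
\[
\frac{\lambda\subw(H)}{480}\le\frac{\lambda\mu(W)}{240}\le\frac{|s|}{\rho}\le15360\,t\ln(15360\,t).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Proposition~\ref{prop:fan} gives a fan of load at most $64$ and size $k>2/\gamma$. By Proposition~\ref{prop:width}, $w=O(k\log k)$. Either $k\ge w$ or $\log k\le\log w$, and in both cases $k=\Omega(w/\log w)$. The statement on embeddings follows from Proposition~\ref{prop:fan-embed}.
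\end{proof}

\section{General-valued CSPs}

We use the framework of~\cite{CRZ22}. A \emph{valued structure} $\sA$ has a finite non-empty universe $A$. For each symbol $f$ of a finite signature, of arity $r\ge1$, it has a function $f^{\sA}:A^r\to\mathbb{Q}_{\ge0}\cup\{\infty\}$. For two structures over the same signature, the cost of a map $h:A\to B$ is
\[
\cost(h)=\sum_{(f,\bx)}f^{\sA}(\bx)\,f^{\sB}(h(\bx)),
\]
where $0\cdot\infty=0$. The least cost is $\opt(\sA,\sB)$. The problem $p$-\VCSP($\C$, $-$) asks for $\opt(\sA,\sB)$, given $\sA\in\C$ and an arbitrary $\sB$, and its parameter is the size of $\sA$.

As the arities are unbounded, we must fix the representation. A pair $(f,\bx)$ is \emph{positive} if $f^{\sA}(\bx)>0$. The structure $\sA$ is given by listing its positive pairs with their values. The structure $\sB$ is given by listing its tuples of finite value with their values. Write $\Set(\bx)$ for the set of entries of $\bx$. The hypergraph $H(\sA)$ has vertex set $A$, the edge $\Set(\bx)$ for each positive pair $(f,\bx)$, and a singleton edge for each element that occurs in no positive pair.

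A valued structure is a \emph{core} if every inverse fractional homomorphism from it to itself is supported on surjective maps. We need only the following two properties, which hold for all arities.

\begin{proposition}[{\cite[Section~3]{CRZ22}}]\label{prop:cores}
\leavevmode
\begin{enumerate}
\item From a valued structure $\sA$ one can compute a core $\sA'$ with $\opt(\sA,\sB)=\opt(\sA',\sB)$ for all $\sB$. It is unique up to isomorphism, and is called the core of $\sA$.
\item From a core $\sA'$ one can compute non-negative rationals $c^*(f,\bx)$ such that every non-surjective map $g:A'\to A'$ satisfies
\[
\sum_{(f,\bx)}f^{\sA'}(\bx)\,c^*(f,\bx)<\sum_{(f,\bx)}f^{\sA'}(\bx)\,c^*(f,g(\bx)).
\]
\end{enumerate}
\end{proposition}

\begin{theorem}[\textbf{Valued classification}]\label{thm:valued}
Let $\C$ be a recursively enumerable class of valued structures, of any arities. If the hypergraphs of the cores of the structures in $\C$ have bounded submodular width, then $p$-\VCSP($\C$, $-$) is fixed-parameter tractable. Otherwise, deciding whether $\opt(\sA,\sB)$ is at most a given number is W[1]-hard.
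\end{theorem}

The tractable half is a routine consequence of known algorithms (compare~\cite{Far13}). The algorithms of Marx~\cite[Section~4]{Marx13} and of Abo Khamis, Ngo, and Suciu~\cite{ANS17} provide the following. Given a CSP instance of size $N$ with hypergraph $H$, they compute a list of tree decompositions of $H$, each equipped with a relation on every bag. An assignment is a solution if and only if it satisfies all the bag relations of some member of the list. The running time is $N^{O(\subw(H))}$ times a computable function of $H$.

\begin{proof}[Proof of Theorem~\ref{thm:valued}]
Suppose that the width is bounded. Given $(\sA,\sB)$, compute the core $\sA'$ of $\sA$. The maps $A'\to B$ of finite cost are the solutions of a CSP instance with hypergraph $H(\sA')$, whose relations can be read off the lists for $\sB$. Compute the decompositions described above. For each of them, charge every positive pair to one bag containing its entries, and minimise the cost by dynamic programming over the bag relations. The smallest value found is $\opt(\sA,\sB)$, or the optimum is $\infty$ if there is no solution.

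Suppose now that the width is unbounded, and take an instance of $p$-\textsc{Clique} with parameter $q\ge2$. Enumerate $\C$ until we find $\sA$ whose core $\sA'$ has at least two elements and such that $K_q$ has a fractional embedding of load at most $128$ into $H(\sA')$. The search terminates by Theorem~\ref{thm:embed}. As in Proposition~\ref{prop:hard}, compute a CSP instance $J$ with hypergraph $H(\sA')$, domains $D_a$, and relations $R_e$, which has a solution if and only if the clique exists.

Take $c^*$ from Proposition~\ref{prop:cores}, and let $M=\sum_{(f,\bx)}f^{\sA'}(\bx)c^*(f,\bx)$. Non-surjective maps on $A'$ exist, so the strict inequality gives $M<\infty$. It also shows that every element of $A'$ occurs in a positive pair: otherwise, moving that element alone would give a non-surjective map with the same sum. So every edge of $H(\sA')$ has the form $\Set(\bx)$ for a positive pair $(f,\bx)$.

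We follow the construction of~\cite{CRZ22}. The universe of $\sB$ is $\{(a,t):a\in A',\ t\in D_a\}$. For each positive pair $(f,\bx)$ of $\sA'$, with $\bx=(x_1,\dots,x_r)$, and each $\tau\in R_{\Set(\bx)}$, put
\[
f^{\sB}\big((x_1,\tau(x_1)),\dots,(x_r,\tau(x_r))\big)=c^*(f,\bx).
\]
All other values are $\infty$. The lists for $\sB$ can be written in fpt time. We claim that $\opt(\sA',\sB)\le M$ if and only if $J$ has a solution. Since $\opt(\sA,\sB)=\opt(\sA',\sB)$, this completes the reduction.

If $\tau$ is a solution of $J$, then $a\mapsto(a,\tau(a))$ has cost $M$. Conversely, let $h$ have cost at most $M$, and write $h(a)=(g(a),h'(a))$. The cost is finite, so $h$ sends every positive pair to a listed tuple. Hence $g$ sends positive pairs to positive pairs, and $\cost(h)=\sum_{(f,\bx)}f^{\sA'}(\bx)c^*(f,g(\bx))$. By the choice of $c^*$, the map $g$ is a bijection. It therefore permutes the positive pairs. Put $\tau=h'\circ g^{-1}$. Any positive pair $(f,\by)$ has $\by=g(\bx)$ for a positive pair $(f,\bx)$. Since $h(\bx)$ is listed, the restriction of $\tau$ to $\Set(\by)$ lies in $R_{\Set(\by)}$. Thus $\tau$ is a solution of $J$.
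\end{proof}

\begin{remark}
A relational structure can be viewed as a left-hand side with value $\infty$ on its tuples and $0$ elsewhere. Its valued core is then its usual core. As $M<\infty$, all values listed for $\sB$ in the proof above are $0$, so the reduction produces an ordinary homomorphism problem. Hence the classification of classes of relational structures in~\cite{CGLP20} also holds under FPT $\ne$ W[1].
\end{remark}

\section{Related problems}\label{sec:related}

We end with three quantitative consequences. Throughout, $w=\subw(H)\ge2$.

The \emph{embedding power} $\emb(H)$ of~\cite{Marx13} is the supremum of the numbers $\alpha$ such that, for all sufficiently large $m$, every graph with $m$ edges has an integral embedding into $H$ of load at most $m/\alpha$.

\begin{proposition}
$\emb(H)=\Omega(w/\log w)$.
\end{proposition}

\begin{proof}
Let $k$ be the size of the fan in Theorem~\ref{thm:embed}. For a graph with $m$ edges, take a fractional embedding of load at most $128\lceil m/k\rceil$ and draw $S_x\sim\omega_x$ independently for each vertex $x$. For an edge $e$ of $H$, the sum $\sum_x|S_x\cap e|$ has mean at most $128m/k+128$ and variance at most $2m|V|^2$. By Chebyshev's inequality and a union bound over $E$, when $m$ is large in terms of $H$ there is an outcome in which all these sums are at most $129m/k$.
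\end{proof}

\begin{proposition}
$\adw(H)=\Omega(w/\log w)$.
\end{proposition}

\begin{proof}
Draw a route $(u,S,v)$ from a complete $\nu$-flow of congestion $\gamma$, and let $P$ be a shortest path from $u$ to $v$ within $S$. Put $\mu(x)=\Pr[x\in P]/(2\gamma)$. For every edge $e$ we have $\Ex|P\cap e|\le2\gamma$, so $\mu$ is a fractional independent set.

It is standard that every tree decomposition has a bag $X$ such that each component $K$ of $V\setminus X$ has $\nu(K)\le1/2$. If $P$ avoids $X$, then $u$ and $v$ lie in the same component. This has probability at most $\sum_K\nu(K)^2\le1/2$. Hence $\mu(X)\ge1/(4\gamma)$, and so $\adw(H)\ge1/(4\gamma)$. Now apply Proposition~\ref{prop:width}.
\end{proof}

For a fixed hypergraph $H$, let $\expo(H)$ be the infimum of the numbers $\alpha\ge1$ such that instances of size $N$ with hypergraph $H$ can be decided in time $O(N^\alpha)$. It is known that $\expo(H)\le\subw(H)$~\cite{ANS17}.

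\begin{proposition}
Let $c$ be the constant from Theorem~\ref{thm:embed}. Every graph $G$ with at most $cw/\log w$ edges satisfies $\expo(H)\ge\expo(G)/130$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:embed} and Proposition~\ref{prop:reduce}, an instance of size $N$ with graph $G$ reduces in time $O(N^{130})$ to an instance with hypergraph $H$.
\end{proof}

Lower bounds for graphs thus transfer to all hypergraphs. If $\expo(K_q)=\Omega(q)$, then $\expo(H)=\Omega(\sqrt{w/\log w})$. If for every large $m$ some graph $G$ with at most $m$ edges has $\expo(G)=\Omega(m/\log m)$, then $\expo(H)=\Omega(w/\log^2w)$. Under the latter hypothesis, submodular width determines the optimal exponent of every hypergraph up to a polylogarithmic factor.

\end{document}
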